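# The Sakellaridis–Venkatesh conjecture for split $p$-adic symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gan and Gomez described the $L^2$-spectrum of several spherical varieties of rank at most three by theta correspondence. We prove the Sakellaridis–Venkatesh conjecture for the split $p$-adic symmetric spaces of simple groups without roots of type N, in every rank. We identify the representations explicitly, prove multiplicity one, and classify the relative discrete series. The new cases include $Sp_{2p}\times Sp_{2q}\backslash Sp_{2p+2q}$, $GL_n\backslash SO_{2n}$, $Spin_{10}\mathbb G_m\backslash E_6$ and $E_6\mathbb G_m\backslash E_7$.

## 1. Introduction

Let $F$ be a non-archimedean local field of characteristic zero, with ring of integers $\mathfrak o$ and uniformizer $\varpi$. Fix an additive character $\psi$ of conductor $\mathfrak o$. We often use the same letter for a variety and its $F$-points.

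A spherical variety $X=H\backslash G$ without roots of type N has a dual group $\check G_X$ and a homomorphism $\iota_X:\check G_X\times SL_2\to\check G$ [SV, KnS]. Conjecture 16.2.2 of [SV] predicts that $L^2(X)$ is a direct integral, over the tempered parameters $\phi$ valued in $\check G_X$, of representations with Arthur parameter $\iota_X\circ(\phi\times\mathrm{id})$.

### Previous results

Gan and Gomez [GG] decomposed $L^2(X)$ for a list of varieties of rank at most three, including $SO_{n-1}\backslash SO_n$, $Spin_9\backslash F_4$, $Sp_6\backslash SL_6$ and $F_4\backslash E_6$. Their answer involves abstractly defined theta lifts. In the exceptional cases they do not determine the irreducibility or the parameters of these lifts.

Gan and Wan [GW] refined the case $SO_{n-1}\backslash SO_n$. Karasiewicz and Savin [KaS] determined the theta correspondence relevant to $Spin_9\backslash F_4$. In arbitrary rank, the known cases include:

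* $GL_n(F)\backslash GL_n(E)$, by Beuzart-Plessis [BP];
* $Sp_{2n}\backslash GL_{2n}$, by Lapid and Offen [LO];
* $GL_n\times GL_n\backslash GL_{2n}$, by Duhamel [Du];
* $Sp_{2n}\backslash GL_{2n+1}$, by Mukherjee [Mu].

For general symmetric spaces, [SV] and [De] reduce the problem to relative discrete series, which they leave undetermined.

### The result

Let $G$ be split, simple and adjoint. Let $\theta$ be an involution of $G$, let $H=(G^\theta)^\circ$, and write $\mathfrak g=\mathfrak h\oplus\mathfrak s$ for the eigenspace decomposition. We take the *split form* of the pair: $H$ is split, and $\mathfrak s$ contains an $F$-split Cartan subspace $\mathfrak a$.

Put $r=\dim\mathfrak a$ and $M_0=Z_G(\mathfrak a)$, so that $M_0^{\rm der}\subset H$. Let $T\subset M_0$ be a split maximal torus, and let $\rho_0$ be the half-sum of a system of positive roots of $M_0$. Let $P=LU$ be the parabolic subgroup whose roots are those with $(\alpha,\rho_0)\ge0$. Then $2\rho_0$ extends to a character of $L$, and $\nu=|2\rho_0|^{1/2}$ lies in the open positive chamber for $P$.

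We consider the following pairs. Up to low-rank coincidences, they are the simple pairs without roots of type N; the proof does not use this fact.

| | $(\mathfrak g,\mathfrak h)$ | $r$ | $M_0^{\rm der}$ | $L^{\rm der}$ | $\dim G/M_0$ |
|---|---|---|---|---|---|
| AII | $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $n\ge2$ | $n-1$ | $nA_1$ | $2A_r$ | $4n(n-1)$ |
| DII | $(\mathfrak{so}_{2m},\mathfrak{so}_{2m-1})$, $m\ge4$ | $1$ | $D_{m-1}$ | $D_2$ | $4m-4$ |
| EIV | $(\mathfrak e_6,\mathfrak f_4)$ | $2$ | $D_4$ | $2A_2$ | $48$ |
| BII | $(\mathfrak{so}_{2m+1},\mathfrak{so}_{2m})$, $m\ge2$ | $1$ | $B_{m-1}$ | $B_1$ | $4m-2$ |
| DI | $(\mathfrak{so}_{2m},\mathfrak{so}_2+\mathfrak{so}_{2m-2})$, $m\ge4$ | $2$ | $D_{m-2}$ | $D_3$ | $8m-12$ |
| CII | $(\mathfrak{sp}_{2p+2q},\mathfrak{sp}_{2p}+\mathfrak{sp}_{2q})$, $p\le q$ | $p$ | $pA_1+C_{q-p}$ | $A_{2r-1}$ | $8pq-2p$ |
| DIII | $(\mathfrak{so}_{2n},\mathfrak{gl}_n)$, $n\ge4$ | $\lfloor n/2\rfloor$ | $rA_1$ | $A_{2r-1}$ | $2n(n-1)-2r$ |
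| EIII | $(\mathfrak e_6,\mathfrak{so}_{10}+\mathfrak{gl}_1)$ | $2$ | $A_3$ | $A_3$ | $60$ |
| EVII | $(\mathfrak e_7,\mathfrak e_6+\mathfrak{gl}_1)$ | $3$ | $D_4$ | $A_5''$ | $102$ |
| FII | $(\mathfrak f_4,\mathfrak{so}_9)$ | $1$ | $B_3$ | $\tilde A_1$ | $30$ |
| AIII | $(\mathfrak{sl}_{p+q},\mathfrak s(\mathfrak{gl}_p+\mathfrak{gl}_q))$, $p\le q$ | $p$ | | | |

The column $M_0^{\rm der}$ comes from the Satake diagram, and $L^{\rm der}$ is read off from $\rho_0$. For EIV, EIII and EVII, the dominant conjugate of $2\rho_0$ has Bourbaki labels $020200$, $120001$ and $2020000$. For FII, $2\rho_0=(5,3,1,0)$ in the usual coordinates.

In the first three rows put $G_X=PGL_{r+1}$. Then $L_{\rm ad}=G_X\times G_X$, with the factors identified by $\theta$ (Lemma 1). For a tempered parameter $\phi$ of $G_X$, put $\tau_\phi=\sigma_\phi^\vee\boxtimes\sigma_\phi$, where $\sigma_\phi$ has parameter $\phi$.

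In the other rows put $G_X=SO_{2r+1}$. Let $\tau_\phi$ be the representation of $PGL_{2r}$ with parameter $\phi$, via $Sp_{2r}(\mathbb C)\subset SL_{2r}(\mathbb C)$.

Define
$$J(\phi)=\text{the Langlands quotient of } i_P^G(\tau_\phi\otimes\nu),$$
where $i_P^G$ is normalized induction. In type AIII define instead $J(\phi)=1_{GL_{q-p}}\times\tau_\phi$. Let $d\phi$ be the natural measure class on tempered parameters, that is, the image of the Plancherel class of $G_X$.

**Theorem.** *For every pair in the table,*
$$L^2(X)\simeq\int^\oplus J(\phi)\,d\phi .$$
*The $J(\phi)$ are irreducible, pairwise non-isomorphic, and unitarizable for almost all $\phi$. The Langlands parameter of $J(\phi)$ is the one attached to the Arthur parameter $\iota_X\circ(\phi\times\mathrm{id})$.*

*In particular, $L^2(X)$ is multiplicity free, and its irreducible subrepresentations are exactly the $J(\phi)$ with $\phi$ discrete.*

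The parameter of $J(\phi)$ is defined by the Langlands classification and the local correspondence for $GL_n$. No conjectural correspondence for exceptional groups is needed.

For example, the spectrum of $Sp_{2p}\times Sp_{2q}\backslash Sp_{2p+2q}$ consists of the Langlands quotients of
$$|\cdot|^{q-p}\times\cdots\times|\cdot|^{1}\times\tau_\phi|\det|^{1/2}\rtimes1 .$$
Indeed, the standard module and its intertwining operator restrict to those of $Sp_{2p+2q}$.

To my knowledge, the theorem is new for CII, DIII and DI outside low-rank cases, and for EIII and EVII. For $F_4\backslash E_6$ it adds irreducibility and the identification of parameters to [GG]. Types AII, BII, DII and FII get a uniform new proof, and AIII is an easy consequence of [Du]. We do not treat real groups, non-symmetric varieties, or roots of type N.

### Method

A Poisson transform embeds $\int^\oplus J(\phi)\,d\phi$ in $L^2(X)$ (§4). This is analogous to Flensted-Jensen's construction [FJ]. The relation between closed-orbit integrals and intertwining operators used there appears in special cases in [LM, LO].

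The main point is surjectivity (§§3, 5, 6). We take a maximal nilpotent orbit in the germ of a relative character of the orthogonal complement. A non-regular orbit is excluded by the mean ergodic theorem, and a regular one by a Radon transform. The test vectors are adapted from Mœglin–Waldspurger [MW]. The first exclusion is a relative analogue of Mœglin's theorem on wave front sets of tempered representations [Mo].

Type AIII is excluded from the discussion until §7, except as an auxiliary case in Lemma 4.

## 2. The Levi variety

Let $z$ be a cocharacter of $T\cap M_0^{\rm der}$ that is a positive multiple of $\rho_0$ under the Killing form. It lies in $H$ and defines $P$. So $P$ is $\theta$-stable, and $P_H=P\cap H=L_HU_H$ is parabolic in $H$.

Let $w\in M_0^{\rm der}(F)\subset H$ represent the longest Weyl element of $M_0$. It centralizes $\mathfrak a$, inverts $z$ and $\nu$, and conjugates $P$ to the opposite parabolic $P^-$. Put $Y=L_H\backslash L$.

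**Lemma 1.** *The split torus $Z(L)$ lies in $H$. In the first three rows, $Y$ is the group variety $PGL_{r+1}$. In the others, $Y=P(GL_r\times GL_r)\backslash PGL_{2r}$. Moreover, $w\tau_\phi\simeq\tau_\phi$.*

*Proof.* The centre $Z(L)$ is connected because $G$ is adjoint. Each element of the little Weyl group $W_X$ is induced by an element of $W(G,T)$ preserving the positive roots of $M_0$. That element fixes $\rho_0$, so it lies in $W(L,T)$. As $W_X$ acts irreducibly and nontrivially on $\mathfrak a$, we get $\mathfrak z(\mathfrak l)\cap\mathfrak a=0$. Hence $Z(L)\subset H$.

Since $Z_L(\mathfrak a)=T$, the pair $(L_{\rm ad},\theta)$ has rank $r$ and is *quasi-split*: a Cartan subspace has a torus as its centralizer. In type $A_{2r-1}$ this forces AIII with $p=q=r$. In type $2A_r$ the involution must swap the factors, since otherwise $\mathfrak a$ would be reducible under $W_X$. As $L$ and $L_H$ are connected and split, $Y$ is as stated.

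In type $A_{2r-1}$, the representation $\tau_\phi$ is self-dual, so every automorphism of $PGL_{2r}$ fixes it. In type $2A_r$, the element $w$ commutes with the swap. It therefore acts by $(x,y)\mapsto(cx,cy)$ or by $(x,y)\mapsto(cy,cx)$, for an automorphism $c$. Since $w$ centralizes $\mathfrak a$, the map $c$ fixes a maximal torus pointwise in the first case and inverts it in the second. Both maps fix $\sigma^\vee\boxtimes\sigma$. ∎

By Harish-Chandra's Plancherel theorem in the group case, and by Duhamel's theorem [Du] for $GL_r\times GL_r\backslash GL_{2r}$,
$$L^2(Y)\simeq\int^\oplus\tau_\phi\,d\phi. \tag{1}$$

**Lemma 2.** *We have $X(F)=H(F)\backslash G(F)$. The dual group of $X$ is that of $G_X$, and $J(\phi)$ has the parameter stated in the theorem.*

*Proof.* By Lemma 1, $T\cap H$ is a split torus. Hence the $F$-points of the open Borel orbit form a single rational orbit. Every $G(F)$-orbit in $X(F)$ is open, so it meets this one. This proves the first assertion.

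Put $A_X=T/(T\cap H)$. Its dual is a maximal torus of $\check G_Y=SL_{r+1}$ or $Sp_{2r}$, embedded in $\check L^{\rm der}$ in the way that gives $\phi\mapsto\tau_\phi$.

By [SV, §2.2] and [KnS], $\check G_X$ has maximal torus $\check A_X$ and Weyl group $W_X$. The map $\iota_X$ extends $\check A_X\hookrightarrow\check T$. On $SL_2$ it is principal in $\check M_0$, with cocharacter $2\rho_0$. Thus $\iota_X$ embeds the semisimple group $\check G_X$ in $Z_{\check G}(2\rho_0)^{\rm der}=\check L^{\rm der}$.

The nonzero weights of $\check A_X$ on $\operatorname{Lie}\check L$ are exactly the roots of $\check G_Y$. All of them are roots of $\check G_X$, because $W_X\supset W_Y$. So $\check G_X=\check G_Y$. The two embeddings agree on a maximal torus, and $\check L^{\rm der}$ is a product of special linear groups, so they are conjugate. Finally, $\nu$ has parameter $2\rho_0(|\cdot|^{1/2})$. ∎

**Lemma 3.** *On $L_H$ we have $\delta_{P_H}=\delta_P^{1/2}\nu$.*

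*Proof.* We show that the algebraic character
$$\kappa=\det(\mathfrak u\cap\mathfrak h)\cdot\det(\mathfrak u\cap\mathfrak s)^{-1}\cdot(2\rho_0)^{-1}$$
of $L_H$ is trivial.

Bracketing with a generic element of $\mathfrak a$ gives a $(T\cap H)$-isomorphism $\mathfrak h/(\mathfrak h\cap\mathfrak m_0)\simeq\mathfrak s/\mathfrak a$. Hence $\mathfrak u\cap\mathfrak h\simeq(\mathfrak u\cap\mathfrak s)\oplus(\mathfrak u\cap\mathfrak m_0)$, and $\kappa$ is trivial on $T\cap H\supset Z(L)$. This settles the first three rows, where $L_H/Z(L)$ is semisimple.

In the other rows it suffices to test $\kappa$ on one central cocharacter of $L_H$ that is not central in $L$. For DI, DIII, EIII and EVII, use the central cocharacter of $H$. It is fixed by $w$, whereas $w$ inverts $\kappa$.

In the three remaining cases take such a cocharacter in $L^{\rm der}$. Since $\det\mathfrak u$ and $2\rho_0$ are characters of $L$, we only need its trace on $\mathfrak u\cap\mathfrak s$ to vanish.

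* **BII.** Here $\mathfrak s$ is the standard representation of $SO_{2m}$. The cocharacter acts only on the plane of $z$-weight zero.
* **CII.** Here $\mathfrak s=V_+\otimes V_-$. Grade $V_\pm$ by $\rho_0$, and let $W_\pm$ be the part of weight $1/2$. Then $\mathfrak u\cap\mathfrak s=(W_+\otimes W_-)\oplus(V_+\otimes V_-^{\ge1})$. The cocharacter has weight $\pm1$ on $W_\pm$, weight $0$ on $V_-^{\ge1}$, and trace $0$ on $V_+$.
* **FII.** Use a maximal torus of $L_H$, with $z$ proportional to $(5,3,1,0)$. The roots $\pm e_4$ of $L$ occur in $\mathfrak s$. So the weights of $\mathfrak s$ are the $\pm e_i$ and one parity class of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$. Those in $\mathfrak u$ are $e_1,e_2,e_3$ and the four vectors with first coordinate $\frac12$. Their fourth coordinates sum to zero. ∎

We also need a parabolic $P'=L'U'\supset P$. For CII with $p<q$, DIII with $n$ odd, EIII and FII, add a simple root to those of $L$ so as to extend $A_{2r-1}$ to $A_{2r}$. In all other cases put $P'=P$.

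The group $P'$ is defined by a cocharacter $z'$ of $Z(L')\subset H$. If $P'\ne P$, then $(L'_{\rm ad},\theta)$ has type $A_{2r}$ and rank $r$. It is therefore the quasi-split pair $(PGL_{2r+1},P(GL_{r+1}\times GL_r))$.

## 3. Nilpotent elements

Subscripts denote centralizers. We use the following facts from [KR]. For $x\in\mathfrak s$, one has $\dim\mathfrak s_x\ge r$, with equality exactly when $\dim G\cdot x=\dim G/M_0$. Call such an $x$ *$\mathfrak s$-regular*. The $\mathfrak s$-regular nilpotent elements form one geometric orbit under $G^\theta=H\,T^\theta$. For any reductive symmetric pair, $\mathfrak s$ contains a regular nilpotent element of $\mathfrak g$ exactly when the pair is quasi-split, and such an element is $\mathfrak s$-regular.

Let $f_0\in\mathfrak l'\cap\mathfrak s$ be regular nilpotent in $\mathfrak l'$. Its $G$-orbit is:

* $(n,n)$ for AII and DIII;
* $(3,1,\dots,1)$ for BII and DII, and $(5,1,\dots,1)$ for DI;
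* $(2p,2p)$ for CII with $p=q$, and $(2p+1,2p+1,1,\dots,1)$ for CII with $p<q$;
* $2A_2$, $A_4$, $A_5''$, $\tilde A_2$ for EIV, EIII, EVII, FII respectively.

The dimensions of these orbits [CM] are those in the last column of the table. So $f_0$ is $\mathfrak s$-regular. Since $\mathfrak a\subset\mathfrak l'$, comparing dimensions gives $\mathfrak s_{f_0}\subset\mathfrak l'$. Also $Z(L')$ is a maximal torus of $H_{f_0}$. As $T\subset L'$, we obtain:

(★) *If $f$ is $\mathfrak s$-regular nilpotent and $A$ is a maximal torus of $H_f$, then $(f,A)$ is $H(\bar F)$-conjugate to $(f_0,Z(L'))$ for some $f_0$ as above.*

Let $C$ be a Levi factor of $H_f^\circ$. We use two facts from Đoković's tables of nilpotent orbits [Dj]; see also [CM, Chapter 9].

**(D1)** For EIV and FII, the only nonzero geometric nilpotent orbits are the orbit of highest weight vectors and the $\mathfrak s$-regular orbit. For the latter, $C$ has type $G_2$.

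**(D2)** For EIII and EVII, $C$ is never trivial. Suppose $f$ has Bala–Carter type $2A_2$ in EIII, or type $3A_1$, $A_3+A_1$ or $A_5$ in EVII. Then $C$ is simple of type $G_2$, $B_3$, $B_4$ or $F_4$.

Recall also that over $F$ an absolutely simple group not of type $A$ is isotropic, and a group of type $G_2$ is split.

**Lemma 4.** *For every nilpotent $f\in\mathfrak s(F)$, there is a split torus $A\subset H_f$ such that $f$ is regular in $\operatorname{Lie}Z_G(A)$.*

*Proof.* For $f=0$, take a split maximal torus of $H$. Its centralizer in $G$ is a torus.

*Types AII, AIII, CII, DIII.* Let $V$ be the standard representation. In the last three types it is $\mathbb Z/2$-graded and $f$ is odd. In AII regard all vectors as homogeneous.

In AIII, decompose $V$ into graded Jordan blocks, and let $A$ scale each block.

In the other types, $H$ preserves a nondegenerate form, and $\langle v,f^kv\rangle=0$ for every homogeneous $v$ and every $k$. This follows from the grading in CII for odd $k$ and in DIII for even $k$. In the remaining cases it holds because $\langle\cdot,f^k\cdot\rangle$ is alternating.

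Let $d$ be maximal with $f^d\neq0$, and choose homogeneous $v,v'$ with $\langle v,f^dv'\rangle\ne0$. Then $F[f]v$ and $F[f]v'$ are graded isotropic Jordan blocks in perfect duality. Split them off and repeat. Let $A$ act by $(t,t^{-1})$ on each pair of blocks. Its centralizer is, up to isogeny and centre, a product of general linear groups of Jordan blocks, in which $f$ is regular.

*Types BII, DII, EIV, FII.* Suppose first that $f$ lies in the geometric orbit of highest weight vectors. In BII and DII this covers every $f\ne0$. Since $H(F)$ acts transitively on the $F$-points of its flag varieties, $f$ is a highest weight vector for a split maximal torus of $H$. Let $A$ be the connected kernel of its weight.

The derived algebra of $Z_G(A)$ is $\mathfrak{sl}_2$ in BII and FII. In DII and EIV it is $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, with $\theta$ swapping the factors. In each case $f$ is regular in it.

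For the remaining orbit in (D1), take a split maximal torus of $C$ and apply (★).

*Types DI, EIII, EVII.* We prove the lemma for all split simply laced reductive groups $G$ with $H=Z_G(\mu)$, where $\mu$ is a minuscule cocharacter and $\mathfrak s=\mathfrak g_1\oplus\mathfrak g_{-1}$. We argue by induction on $\dim G$, first over $\bar F$ and then over $F$.

We may assume that $G$ is simple and adjoint. If $H_f$ contains a nontrivial split torus, the induction hypothesis applies to its centralizer, which contains $\mu$. By the cases already treated, it suffices to find such a torus in types DI, EIII and EVII.

In DI, $f=(x,y)$ is a pair of vectors in a split quadratic space of dimension at least $6$. The invariants $\langle x,y\rangle$ and $\langle x,x\rangle\langle y,y\rangle$ vanish. So the form has rank at most one on the span of $x$ and $y$, and some hyperbolic plane is orthogonal to both. Its special orthogonal group is the required torus.

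In EIII and EVII over $\bar F$, the torus exists by (D2).

Now work over $F$. By the result over $\bar F$, the element $f$ is regular in the Lie algebra of a geometric Levi subgroup $M$ containing $\mu$. Note that $Z(M)\subset H_f$. If the rational character $\det\mathfrak g_1$ is nontrivial on $H_f^\circ$, then $H_f$ contains a nontrivial split torus.

Otherwise $\mu$ is orthogonal to the centre of $\mathfrak m$, so $\mu\in[\mathfrak m,\mathfrak m]$. Each simple factor of $\mathfrak m$ is a quasi-split pair of the kind under consideration. It is therefore of type AIII$(a,b)$ with $|a-b|\le1$. Normalize roots to have square length $2$. The factor then contributes
$$\frac{ab}{a+b}\in\Big\{\tfrac12,\tfrac23,1,\tfrac65,\tfrac32,\tfrac{12}7,\dots\Big\}$$
to $(\mu,\mu)$.

We have $(\mu,\mu)=4/3$ in $E_6$ and $(\mu,\mu)=3/2$ in $E_7$. So $M$ has type $2A_2$ in $E_6$, and type $3A_1$, $A_3+A_1$ or $A_5$ in $E_7$. By (D2), $C$ is isotropic. ∎

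**Proposition 5.** *Every nilpotent $H(F)$-orbit in $\mathfrak s(F)$ contains an element $f$ admitting an $F$-cocharacter $\lambda$ of $H_f$ such that either*

1. *$\lambda$ has a positive weight on $\mathfrak s_f$, or*
2. *$\lambda=z'$ and $\mathfrak s_f\subset\mathfrak l'$.*

*Proof.* Take $A$ from Lemma 4 and put $M=Z_G(A)$. Replace $A$ by the split torus $(Z(M)\cap H)^\circ$. Since $f$ is regular in $\mathfrak m$, this is a maximal torus of $H_f$.

If $A$ acts nontrivially on $\mathfrak s_f$, the first alternative holds. Otherwise $\mathfrak s_f\subset\mathfrak m$. Then $\dim\mathfrak s_f$ is the rank of $(M,\theta)$, which is at most $r$. So $f$ is $\mathfrak s$-regular.

By (★), some cocharacter of $A$ is $H(\bar F)$-conjugate to $z'$. Both cocharacters are defined over $F$ and $H$ is split, so they are $H(F)$-conjugate. This gives the second alternative. ∎

## 4. The Poisson and Radon transforms

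Let $x_0\in X$ be the base point. Consider functions $\Psi$ on $G$ that are right invariant under an open subgroup and satisfy
$$\Psi(ulg)=\delta_{P_H}(l)\Psi(g)\qquad(u\in U,\ l\in L_H).$$
By Lemma 3, $\Psi_g(l)=(\delta_P^{1/2}\nu)(l)^{-1}\Psi(lg)$ is a function on $Y$.

Let $I$, respectively $I_2$, be the space of those $\Psi$ for which all $\Psi_g$ lie in $C_c^\infty(Y)$, respectively $L^2(Y)$. Thus
$$I=i_P^G(C_c^\infty(Y)\otimes\nu)\subset I_2=i_P^G(L^2(Y)^\infty\otimes\nu).$$
For $\Psi\in I$ and a function $\Phi$ on $X$, define
$$\mathcal P\Psi(x_0g)=\int_{P_H\backslash H}\Psi(hg)\,dh,\qquad R\Phi(g)=\int_{U_H\backslash U}\Phi(x_0ug)\,du .$$
The first integral is over a compact space. Define $R'$ in the same way as $R$, using $U'$.

With compatible measures,
$$\int_X\mathcal P\Psi\cdot\overline\Phi=\int_{UL_H\backslash G}\Psi\cdot\overline{R\Phi}, \tag{2}$$
because both sides equal $\int_{P_H\backslash G}\Psi(g)\overline{\Phi(x_0g)}\,dg$. This holds for nonnegative functions, and in general under absolute convergence.

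**Proposition 6.** *We have $\mathcal PI\subset L^2(X)$, and its closure is isomorphic to $\int^\oplus J(\phi)\,d\phi$.*

*Proof.* Put $\tilde\Psi(g)=\Psi(wg)$ and
$$\tilde\Psi_g(l)=(\delta_P^{1/2}\nu)(l)\tilde\Psi(lg)=\Psi_{wg}(wlw^{-1}).$$
The map $\Psi\mapsto\tilde\Psi$ identifies $I$ with $i_{P^-}^G(C_c^\infty(Y)\otimes\nu^{-1})$, and similarly for $I_2$.

The cell $P_HwU_H$ has full measure in $H$. Hence
$$R\mathcal P\Psi(g)=\int_{U_H\backslash U}\int_{U_H}\Psi(wu'ug)\,du'\,du=\int_U\tilde\Psi(ug)\,du .$$
Let $K_0$ be a maximal compact subgroup with $G=PK_0$. By (2), at first for nonnegative $\Psi,\Psi'$,
$$\langle\mathcal P\Psi,\mathcal P\Psi'\rangle=B(\Psi,\Psi'):=\int_{K_0}\int_U\langle\Psi_k,\tilde\Psi'_{uk}\rangle_{L^2(Y)}\,du\,dk. \tag{3}$$

The inner integral is the standard intertwining integral from $P^-$ to $P$. Its exponent $\nu^{-1}$ is strictly positive for $P^-$.

For vectors of a fixed level in any tempered unitary representation of $L$, one has
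$$|\langle lv,v'\rangle|\le c\,\|v\|\,\|v'\|\,\Xi_L(l),$$
where $\Xi_L$ is Harish-Chandra's function and $c$ depends only on the level [CHH]. The intertwining integral with a strictly positive exponent converges with $\Xi_L$ in place of the matrix coefficient [Wa, §IV.2]. By (1), $L^2(Y)$ is tempered.

So $B$ converges absolutely on $I_2$. It is also continuous on the Hilbert space $I_2^K$, for each compact open subgroup $K$. It follows that $\mathcal PI\subset L^2(X)$ and that (3) holds on all of $I$. Since $I^K$ is dense in $I_2^K$, the form $B$ is positive semidefinite on $I_2$.

By [Be2], the isomorphism (1) is given on $C_c^\infty(Y)$ by equivariant maps $p_\phi:C_c^\infty(Y)\to\tau_\phi$, surjective for almost all $\phi$. The same bound and the Cauchy–Schwarz inequality justify writing
$$B=\int B_\phi\,d\phi,\qquad B_\phi(\Psi,\Psi')=\langle p_\phi\Psi,\ \mathcal M_\phi\,p_\phi\tilde\Psi'\rangle .$$
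Here $\mathcal M_\phi:i_{P^-}^G(\tau_\phi\nu^{-1})\to i_P^G(\tau_\phi\nu^{-1})$ is the standard operator. The bracket is the perfect sesquilinear pairing between $i_P^G(\tau_\phi\nu)$ and $i_P^G(\tau_\phi\nu^{-1})$.

By the Langlands classification, $\mathcal M_\phi$ has nonzero irreducible image. Therefore $I$ modulo the left kernel of $B_\phi$ is an irreducible quotient of $i_P^G(\tau_\phi\nu)$. It is thus $J(\phi)$. The classification also shows that the $J(\phi)$ are pairwise non-isomorphic.

For a Borel set $Z$ of parameters, the spectral projection $1_Z$ of $L^2(Y)$ acts on $I_2$. It commutes with $\Psi\mapsto\tilde\Psi$, because $w\tau_\phi\simeq\tau_\phi$. Hence
$$\int_ZB_\phi(\Psi,\Psi)\,d\phi=B(1_Z\Psi,1_Z\Psi)\ge0 .$$
As $I$ has countable dimension, $B_\phi$ is positive semidefinite for almost all $\phi$. It then defines an invariant inner product on $J(\phi)$.

We obtain an equivariant isometry $\overline{\mathcal PI}\to\int^\oplus J(\phi)\,d\phi$. Its image is fibrewise dense. It is also stable under all $1_Z$, being the closure of the image of $I_2$. So the isometry is onto. ∎

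Let $\mathcal V$ be the orthogonal complement of $\mathcal PI$ in $L^2(X)$. It remains to prove that $\mathcal V=0$.

**Lemma 7.** *If $\Phi\in\mathcal V$ is a smooth vector, then $R'\Phi$ converges absolutely and vanishes identically.*

*Proof.* Apply (2) to $|\Phi|$ and to nonnegative $\Psi$. Since $R|\Phi|$ is right invariant under an open subgroup, it is finite everywhere. Then (2) gives $R\Phi=0$. This proves the lemma if $P'=P$.

Suppose $P'\ne P$. By Fubini's theorem and smoothness, $R'|\Phi|$ is also finite everywhere. Write $L'_{\rm ad}=PGL(V_+\oplus V_-)$, with $\dim V_+=r+1$ and $\dim V_-=r$. After dualizing if necessary, $P\cap L'$ is the stabilizer of a line $\ell$. By Lemma 1, $\ell\subset V_+$.

Fix $g$, and put $\Gamma(A)=R'\Phi(\exp(A)g)$ for $A\in E=\operatorname{Hom}(V_-,V_+)$. This function is invariant under a lattice of translations and under a compact open subgroup of $GL(V_+)\times GL(V_-)$. The equation $R\Phi=0$ gives
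$$\int_{\operatorname{Hom}(V_-,\ell)}\Gamma(A+A')\,dA'=0\qquad(A\in E), \tag{4}$$
with absolute convergence. Conjugating by $L'\cap H$, we get (4) for every line $\ell\subset V_+$.

Suppose $\Gamma\neq0$. Its Fourier transform $\hat\Gamma$ is a distribution on $\operatorname{Hom}(V_+,V_-)$. Choose a point $\xi_0$ of maximal rank $k\le r$ in its support. The compact open subgroup has open orbits on the manifold $\Sigma$ of maps of rank $k$. So on a small compact open neighbourhood $\Omega$ of $\xi_0$, the distribution $\hat\Gamma$ is a nonzero multiple of a smooth positive measure $m$ on $\Sigma$.

Choose $0\ne v\in\ker\xi_0$. Apply (4) with $\ell=Fv$, exhausting $\operatorname{Hom}(V_-,\ell)$ by lattices. The truncated integrals tend to zero as distributions in $A$. Taking Fourier transforms gives
$$|\varpi|^{-jr}\,m\{\xi\in\Sigma\cap\Omega:\ \|\xi v\|\le|\varpi|^j\}\longrightarrow0 .$$
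But $\{\xi v=0\}$ is a submanifold of $\Sigma$ through $\xi_0$, of codimension $k\le r$. So the left side is bounded below by a positive constant. This contradiction shows that $\Gamma=0$. ∎

## 5. A contraction attached to a nilpotent orbit

Let $f\in\mathfrak s$ be nilpotent, and assume that its $H(F)$-orbit $\mathcal O$ carries an invariant measure. Let $\lambda$ be an $F$-cocharacter of $H_f$, and put $b=\lambda(\varpi^{-1})$. Let $N$ and $N^-$ be the unipotent subgroups given by the positive and negative weights of $\lambda$.

For a graded subquotient $W$ of $\mathfrak g$, put $d(W)=|\det(b\mid W_{>0})|$. Set
$$\beta=d(\mathfrak s/\mathfrak s_f),\qquad\gamma=d(\mathfrak s).$$

Using the Killing form, define $\omega(B,A)=\langle f,[B,A]\rangle$. This is a perfect $\lambda$-invariant pairing between $\mathfrak s/\mathfrak s_f$ and $\mathfrak h/\mathfrak h_f$. The invariant measure forces $|\det(b\mid\mathfrak h/\mathfrak h_f)|=1$. Together these facts give
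$$d(\mathfrak h/\mathfrak h_f)=\beta. \tag{5}$$

Choose graded $\mathfrak o$-lattices $\Lambda_{\mathfrak h}\subset\mathfrak h$ and $\Lambda_{\mathfrak s}\subset\mathfrak s$ whose images in $\mathfrak h/\mathfrak h_f$ and $\mathfrak s/\mathfrak s_f$ are dual under $\omega$. For a large integer $n$, write
$$(A,B)=\exp(\varpi^nA)\exp(\varpi^nB),\qquad\chi(A,B)=\psi(\varpi^{-n}\langle f,B\rangle).$$
Here $A\in\mathfrak h$ and $B\in\mathfrak s$ range over bounded sets independent of $n$. In these coordinates Haar measure is proportional to $dA\,dB$.

The Campbell–Hausdorff formula gives
$$(A,B)(A',B')=\big(A+A'+O(\varpi^n),\ B+B'+\varpi^n[B,A']+O(\varpi^{2n})\big).$$
So, for $n$ large,
$$\chi\big((A,B)(A',B')\big)=\chi(A,B)\,\chi(A',B')\,\psi(\omega(B,A')). \tag{6}$$

The set $K=\{(A,B):A\in\Lambda_{\mathfrak h},B\in\Lambda_{\mathfrak s}\}$ equals $\exp\varpi^n(\Lambda_{\mathfrak h}\oplus\Lambda_{\mathfrak s})$. It is a compact open subgroup with an Iwahori factorization relative to $\lambda$. By (6), $\chi$ is a character of $K$. It is trivial on $K\cap H$, $K\cap N$ and $K\cap N^-$, and $\chi(bkb^{-1})=\chi(k)$ for $k\in K$.

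Let $e$ be the idempotent projecting onto $(K,\chi)$-equivariant vectors. Put
$$e'=beb^{-1},\qquad S=\beta\,eb^{-1}e,\qquad N_j=b^j(K\cap N)b^{-j}.$$
The groups $N_j$ increase to $N$. Write $\mathrm{av}_{N_j}$ for averaging over $N_j$. If $v=ev$, the Iwahori factorization gives $e'v=\mathrm{av}_{N_1}v$. By induction,
$$S^jv=\beta^j\,b^{-j}\,\mathrm{av}_{N_j}v. \tag{7}$$

**Lemma 8.** *For $n$ large, $\|S\|\le1$ in every unitary representation of $G$.*

*Proof.* We have $S^*S=\beta^2ee'e=\beta^2\,\mathrm{av}_{u\in N_1}(eue)$. An element $u=(A,B)\in N_1$ normalizes $K$. By (6), for $k=(A',B')\in K$,
$$\chi(uku^{-1})=\chi(k)\,\psi\big(\omega(B,A')-\omega(B',A)\big).$$
So $eue=0$ unless $A\in\Lambda_{\mathfrak h}+\mathfrak h_f$ and $B\in\Lambda_{\mathfrak s}+\mathfrak s_f$. By (5), these elements form a proportion $\beta^{-2}$ of $N_1$. ∎

Let $\pi$ be an irreducible unitary representation with a nonzero $H$-fixed generalized vector $\eta$. For a smooth compactly supported measure $m$ on $G$, put
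$$D(m)=\langle\pi(m)\eta,\eta\rangle .$$
This depends only on the image of $m$ in $X$.

We use the theorem of Rader and Rallis [RR, Theorem 7.11]: *near $0$ in the chart $B\mapsto x_0\exp B$, the relative character $D$ is the Fourier transform of an $H$-invariant distribution $\Theta$ on $\mathfrak s$ supported on the nilpotent cone.* (To work with a full fixed-point group, apply this on the simply connected cover and average over the finite cokernel in $H(F)$.)

Here $\Theta\neq0$, since $D$ is positive on the Haar measure of any sufficiently small compact open subgroup. There are finitely many nilpotent $H(F)$-orbits, so some orbit $\mathcal O$ is open in the support of $\Theta$. On the open set
$$\mathfrak s^\circ=\mathfrak s\smallsetminus(\operatorname{supp}\Theta\smallsetminus\mathcal O),$$
the distribution $\Theta$ is a nonzero multiple of a positive invariant measure on $\mathcal O$. The construction above therefore applies to any $f\in\mathcal O$ and any $\lambda$.

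**Lemma 9.** *For such $f$ and $\lambda$, and $n$ large, the vector $v=e\eta$ is nonzero and $Sv=v$.*

*Proof.* We have $\|v\|^2=D(e)$. Since $b\in H$, we also have $\langle Sv,v\rangle=\beta D(e'e)$.

We compute the images of $e$ and $e'e$ in $X$, in the coordinate $x_0\exp(\varpi^nC)$. For a lattice $\Lambda\subset\mathfrak s$, let $m_\Lambda$ be its Haar probability measure multiplied by $\psi(-\varpi^{-n}\langle f,C\rangle)$. The image of $e$ is $m_{\Lambda_{\mathfrak s}}$.

For $e'e$, take $k'=(A',B')\in bKb^{-1}$ and $k=(A,B)\in K$. Let $C$ be the second coordinate of $k'k$. By (6),
$$\chi(k')^{-1}\chi(k)^{-1}=\psi(-\varpi^{-n}\langle f,C\rangle)\,\psi(\omega(B',A)).$$
For fixed $A',B',A$, the map $B\mapsto C$ is a small analytic perturbation of translation by $B'$. It is therefore a measure-preserving bijection from $\Lambda_{\mathfrak s}$ to $B'+\Lambda_{\mathfrak s}$.

Integrating over $A$ now imposes the condition $B'\in\Lambda_{\mathfrak s}+\mathfrak s_f$. This holds on a proportion $\beta^{-1}$ of $b\Lambda_{\mathfrak s}$. So the image of $e'e$ is $\beta^{-1}m_{\Lambda_1}$, where
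$$\Lambda_1=\Lambda_{\mathfrak s}+\big(b\Lambda_{\mathfrak s}\cap(\Lambda_{\mathfrak s}+\mathfrak s_f)\big).$$

The Fourier transform of $m_\Lambda$, in the variable $\varpi^nC$, is the characteristic function of
$$\Omega_n(\Lambda)=\varpi^{-2n}(f+\varpi^n\Lambda^*),$$
where $\Lambda^*$ is the dual lattice.

Since $\Lambda_{\mathfrak s}\subset\Lambda_1\subset\Lambda_{\mathfrak s}+\mathfrak s_f$, the lattices $\Lambda_1^*\subset\Lambda_{\mathfrak s}^*$ have the same intersection with $\mathfrak s_f^\perp=[\mathfrak h,f]=T_f\mathcal O$. If $\xi$ is bounded and $f+\varpi^n\xi\in\mathcal O$, then $\xi$ lies within $O(\varpi^n)$ of $T_f\mathcal O$.

Nilpotent orbits are stable under multiplication by squares, by the Jacobson–Morozov theorem. Hence, for $n$ large, $\Omega_n(\Lambda_{\mathfrak s})$ and $\Omega_n(\Lambda_1)$ lie in $\mathfrak s^\circ$ and meet $\mathcal O$ in the same nonempty compact open set. It follows that
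$$\beta D(e'e)=D(e)\ne0 .$$
Thus $\langle Sv,v\rangle=\|v\|^2\neq0$. Lemma 8 gives $Sv=v$. ∎

## 6. Surjectivity

Suppose $\mathcal V\ne0$, and write $\mathcal V=\int^\oplus\pi_\zeta\,d\zeta$ with $\pi_\zeta$ irreducible. By [Be2], the projection $C_c^\infty(X)\to\mathcal V$ has components
$$\alpha_\zeta(\Phi)=\int_X\Phi(x_0g)\,\pi_\zeta(g^{-1})\eta_\zeta\,dg .$$
Here $\eta_\zeta$ is an $H$-fixed generalized vector, nonzero for almost all $\zeta$.

For each nilpotent orbit with an invariant measure, fix $(f,\lambda)$ as in Proposition 5 and lattices as in §5. For each large $n$, define $\Phi_0\in C_c^\infty(X)$ by $\Phi_0(x_0k)=\chi(k)$ for $k\in K$, and $\Phi_0=0$ outside $x_0K$. Then $\alpha_\zeta(\Phi_0)=\operatorname{vol}(x_0K)\,e\eta_\zeta$.

There are only countably many choices of orbit and $n$. By Lemma 9, for one of them the measurable set
$$Z=\{\zeta:\ \alpha_\zeta(S\Phi_0)=\alpha_\zeta(\Phi_0)\ne0\}$$
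has positive measure. Fix this choice. Let $\Phi$ be the orthogonal projection of $\Phi_0$ to $\int_Z^\oplus\pi_\zeta\,d\zeta\subset\mathcal V$. Then
$$e\Phi=\Phi,\qquad S\Phi=\Phi,\qquad\operatorname{vol}(x_0K)\,\Phi(x_0)=\langle\Phi,\Phi_0\rangle=\|\Phi\|^2>0. \tag{8}$$

In $(N\cap H)\backslash N$ we have $\operatorname{vol}(x_0N_j)=\gamma^j\operatorname{vol}(x_0N_0)$. So (7) gives, for every $\Phi_1\in eL^2(X)$,
$$(S^j\Phi_1)(x_0)=\Big(\frac\beta\gamma\Big)^j\frac1{\operatorname{vol}(x_0N_0)}\int_{x_0N_j}\Phi_1 . \tag{9}$$

**First alternative of Proposition 5.** Here $\gamma>\beta$.

We claim that $x_0N\cap x_0K=x_0N_0$. A point of the intersection can be written as $x_0\exp B$ with $B\in\mathfrak s_{>0}$. It can also be written as $x_0\exp B'$ with $B'\in\varpi^n\Lambda_{\mathfrak s}$. Applying $g\mapsto\theta(g)^{-1}g$ gives $\exp2B=\exp2B'$. Taking logarithms gives $B=B'$, which proves the claim.

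Since $\Phi_0=1$ on $x_0N_0$, formula (9) yields
$$\langle S^j\Phi_0,\Phi_0\rangle=(\beta/\gamma)^j\,\|\Phi_0\|^2\longrightarrow0 .$$
By Lemma 8, $S$ is a contraction. By the mean ergodic theorem, the Cesàro means of $S^j\Phi_0$ converge to the orthogonal projection of $\Phi_0$ on $\ker(S-1)$. The displayed limit shows that this projection is zero. Hence $\langle\Phi,\Phi_0\rangle=0$, contradicting (8).

**Second alternative.** Here $\gamma=\beta$ and $N=U'$. Apply (9) to $\Phi$ and let $j\to\infty$, using the absolute convergence in Lemma 7. By (8),
$$R'\Phi(1)=\operatorname{vol}(x_0N_0)\,\Phi(x_0)\ne0 .$$
This contradicts Lemma 7.

Thus $\mathcal V=0$. Proposition 6 and Lemma 2 now give the decomposition and the parameters. The $J(\phi)$ are pairwise non-isomorphic, so the irreducible subrepresentations of $L^2(X)$ correspond to the atoms of $d\phi$. These are the discrete parameters. This proves the theorem outside type AIII.

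## 7. Type AIII

This case follows from [Du] by the unfolding method of [SV, §9.5]. Work in $GL(V)$, where $V=V_+\oplus V_-$ has dimensions $p\le q$. Take $H=GL(V_+)\times GL(V_-)$ and $N=\operatorname{Hom}(V_+,V_-)$.

The characters $\chi(n)=\psi(\operatorname{tr}\xi n)$ with $\xi:V_-\to V_+$ surjective form one $H$-orbit of full measure in $\hat N$. Fourier transform on $N$ and unitary induction in stages give
$$L^2(X)\simeq\operatorname{Ind}_{HN}^{GL(V)}L^2(N)\simeq\operatorname{Ind}_{H_\chi N}^{GL(V)}\chi .$$

Let $Q$ be the stabilizer of $V_0=\ker\xi$. The group $H_\chi N$ lies in $Q$ and contains the kernel of $Q\to GL(V/V_0)$. The character $\chi$ is trivial on that kernel. The image of $H_\chi N$ in $GL_{2p}$ is the Shalika subgroup, with its Shalika character.

The case $p=q$ identifies the Shalika $L^2$-space with $L^2(GL_p\times GL_p\backslash GL_{2p})$. Therefore Duhamel's theorem gives
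$$L^2(X)\simeq\int^\oplus 1_{GL_{q-p}}\times\tau_\phi\ d\phi .$$
These representations are irreducible by [Be1]. Their Arthur parameters are $\phi\oplus S_{q-p}$, where $S_{q-p}$ is the $(q-p)$-dimensional irreducible representation of the Arthur $SL_2$. These are the parameters $\iota_X\circ(\phi\times\mathrm{id})$, and distinct $\phi$ give non-isomorphic representations. This completes the proof of the theorem. ∎
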